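\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\St}{\widetilde{\Sigma}_c}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\pt}{\mathsf{x}}

\begin{document}
\title{The Contact Type Energies of the Circular Restricted Three-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract: For every mass ratio, we determine the regular energies $c$ at which the regularized energy hypersurface of the circular restricted three-body problem, planar or spatial, is of contact type, with Reeb flow a positive reparametrization of the Hamiltonian flow. This happens if and only if $c<H(L_4)$ or $c\geq0$, where $H(L_4)$ is the energy of the triangular Lagrange points. Unbounded components are included.

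Below $H(L_4)$ the proof uses a Liouville vector field written in polar coordinates whose center moves with the satellite. Between $H(L_4)$ and $0$ the obstruction comes from long, nearly parabolic excursions. No step is computer-assisted.

\section{Introduction}

The circular restricted three-body problem goes back to Euler, Lagrange and Jacobi. Two primaries of masses $m_1,m_2>0$, with $m_1+m_2=1$, move on circles and attract a massless satellite. In rotating coordinates the motion has an autonomous Hamiltonian $H$, see \eqref{H}. Its critical points are the five Lagrange points, and
\[
H(L_1)<H(L_2)\leq H(L_3)<H(L_4)=H(L_5)=-\tfrac12(3-m_1m_2).
\]
The methods of contact topology apply to an energy level only if it is of contact type. This is automatic for regular levels of kinetic plus potential energy, but it can fail in the presence of the Coriolis force.

Albers, Frauenfelder, van Koert and Paternain \cite{AFKP} proved that the bounded components of the regularized planar problem are of contact type below $H(L_1)$ and slightly above it. They expected the same at every energy. Cho, Jung and Kim \cite{CJK} extended their theorem to the spatial problem. These results underlie the recent applications of holomorphic curves and Floer theory, see for instance \cite{BF,LS1}. For sufficiently small mass ratios, Liu and Salom\~ao \cite{LS2} constructed contact forms up to slightly above $H(L_2)$, on a compact part of the level containing the primaries.

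In the opposite direction, Nicholls \cite{Nicholls} observed that positive energies are of contact type and asked what happens in between. For small mass ratios and energies between $-\sqrt2$ and $0$ he found periodic orbits of negative action. They obstruct the contact condition in the spatial problem. In the planar problem they are not contractible, and they only restrict the cohomology class of a possible contact form.

We answer this question for all mass ratios and all regular energies. As in \cite{Nicholls}, contact type means that the Reeb flow is a \emph{positive} reparametrization of the Hamiltonian flow (Definition~\ref{def}). Our result, Theorem~\ref{main}, is that both in the plane and in space
\[
\text{the regularized level $\St$ is of contact type}
\iff c<H(L_4)\ \text{ or }\ c\geq 0 .
\]
Thus the contact condition survives the opening of all three collinear necks. It is lost exactly when the forbidden regions around $L_4$ and $L_5$ disappear from the plane of the primaries.

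Our starting point is the method used by Arsie and Y\i lmaz \cite{AY} for the problem on $\mathbb S^2$, which originates in \cite{AFKP}. They write a Liouville vector field in polar coordinates and control the terms involving the velocity by the Cauchy--Schwarz inequality and the energy relation. They then carry the transversality through Moser's regularization and glue primitives whose difference is exact. Their polar coordinates are centered at a primary. We let the center move along the line of the primaries, at a position determined by the angular momenta of the satellite about the two of them. Below $H(L_4)$ this center moves monotonically while the satellite stays on one side of that line. The resulting Liouville field is singular along one hypersurface, but the flow crosses that hypersurface in only one direction, so a closed one-form compensates for the singularity.

The paper is organized as follows. Section 2 contains a criterion for contact type on non-compact manifolds. In Section 3 we introduce the Hamiltonian and its regularization, and treat $c\geq0$. In Section 4 we construct the Liouville field, and in Section 5 we prove the contact condition for $c<H(L_4)$. In Section 6 we show that it fails for $H(L_4)<c<0$.

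\section{Preliminaries on Hypersurfaces of Contact Type}

Let $\Sigma$ be a regular energy level and $\omega$ the restriction of the symplectic form. Let $X$ be a positive multiple of the Hamiltonian vector field, so that $X$ spans $\ker\omega$.

\begin{definition}\label{def}
$\Sigma$ is of contact type if it carries a smooth one-form $\alpha$ with $d\alpha=\omega$ and $\alpha(X)>0$.
\end{definition}

Such an $\alpha$ is a contact form, with Reeb field $X/\alpha(X)$. We impose no condition at infinity. We use the convention $i_{X_H}\omega=-dH$. If $Y$ is a Liouville vector field and $\alpha=i_Y\omega$, then $\alpha(X_H)=dH(Y)$, so the inequality says that $Y$ is transverse to $\Sigma$ and points towards higher energy.

On compact manifolds the contact condition can be tested on invariant measures, an idea due to Sullivan \cite{Sullivan} and McDuff \cite{McDuff}. We need a non-compact version. By an orbit segment we mean one of finite positive duration, and $[G]_\Gamma$ denotes the increment of a function $G$ along a segment $\Gamma$.

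\begin{proposition}\label{criterion}
Suppose that $X$ is complete. Let $\alpha_0$ be a primitive of $\omega$, let $\beta$ be a closed one-form and let $\Pi\subset\Sigma$ be a closed set. Assume that
\begin{enumerate}
\item[\textup{(H1)}] $\alpha_0(X)\geq1$ outside a compact set;
\item[\textup{(H2)}] $\beta(X)\geq0$ everywhere, and $\beta(X)>0$ on $\Pi$;
\item[\textup{(H3)}] there is a continuous $G:\Sigma\setminus\Pi\to\mathbb R$ such that $\int_\Gamma\alpha_0+[G]_\Gamma>0$ for every orbit segment $\Gamma\subset\Sigma\setminus\Pi$.
\end{enumerate}
Then $\omega$ has a primitive $\alpha$ with $\inf\alpha(X)>0$.
\end{proposition}

\begin{proof}
The flow $\phi_s$ of $X$ preserves $\omega$. Hence, for $k\in\mathbb N$,
\[
\alpha_k:=\frac1k\int_0^k\phi_s^*(\alpha_0+k\beta)\,ds
\]
is a primitive of $\omega$. We claim that $\alpha_k(X)\geq1/k$ everywhere for some $k$.

Suppose not, and put $g=\alpha_0(X)$ and $h=\beta(X)$. For every $k$ there is an orbit segment of duration $k$ whose normalized time measure $\nu_k$ satisfies
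\[
\int(g+kh)\,d\nu_k<1/k .
\]
Along a subsequence, $\nu_k$ converges, against continuous functions of compact support, to an invariant measure $\nu$ of mass at most $1$.

By (H1), $g$ is bounded below. So $\int h\,d\nu_k\to0$, and therefore $\int h\,d\nu=0$. By (H2), the invariant set $\operatorname{supp}\nu$ is disjoint from $\Pi$. The negative part of $g-1$ has compact support, whence
\[
\int(g-1)\,d\nu\leq\liminf\int(g-1)\,d\nu_k\leq-1 .
\]
It follows that $\nu\neq0$, that $g\in L^1(\nu)$, and that $\int g\,d\nu\leq0$.

On $\operatorname{supp}\nu$ define
\[
g_1=\int_0^1g\circ\phi_s\,ds,\qquad e=\min\{1,\ g_1+G\circ\phi_1-G\}.
\]
By (H3) we have $0<e\leq1$. Moreover,
\[
\sum_{l=0}^{k-1}(g_1-e)(\phi_l\pt)\geq G(\pt)-G(\phi_k\pt).
\]
By Poincar\'e recurrence, for $\nu$-almost every $\pt$ the right-hand side is bounded along a sequence $k\to\infty$. So the Birkhoff average of $g_1-e$ is nonnegative almost everywhere. The ergodic theorem gives $\int g\,d\nu=\int g_1\,d\nu\geq\int e\,d\nu>0$, a contradiction.
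\end{proof}

\section{The Hamiltonian and Its Regularization}

Write $q=(x,y,z)$. The planar problem is the case $z=p_z=0$, and Sections 3--5 apply to both problems. We place the primaries at $q_i=(x_i,0,0)$, where $x_1=-\frac12$ and $x_2=\frac12$. Their center of mass is $q_0=(x_0,0,0)$, with $x_0=\frac12(m_2-m_1)$. Put $r_i=|q-q_i|$, and let $(\varrho,\vartheta)$ be the polar coordinates of $(x-x_0,y)$. The Hamiltonian is
\begin{equation}\label{H}
H=\tfrac12|p|^2-V-J,\qquad V=\frac{m_1}{r_1}+\frac{m_2}{r_2},\qquad J=(x-x_0)p_y-yp_x .
\end{equation}
We set $\lambda=p\cdot dq$, $\omega=d\lambda$ and $\Sigma_c=H^{-1}(c)$. Throughout, $c$ is a regular value and a dot denotes the derivative along $X_H$. The velocity is
\[
v=\dot q=(p_x+y,\ p_y-x+x_0,\ p_z),
\]
and $H=\frac12|v|^2-\frac12\varrho^2-V$. Define
\[
c_*:=H(L_4)=-\tfrac12(3-m_1m_2)\leq-\tfrac{11}8,\qquad
w(r):=r^2+\frac2r-3=\frac{(r-1)^2(r+2)}r .
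\]
Since $\sum m_ir_i^2=\varrho^2+z^2+m_1m_2$, the energy relation reads
\begin{equation}\label{energy}
2(H-c_*)=|v|^2+z^2-m_1w(r_1)-m_2w(r_2).
\end{equation}
With $\sigma_i:=1-r_i^{-3}$, the horizontal equations of motion are
\begin{equation}\label{motion}
\ddot x-2\dot y=\sum m_i\sigma_i(x-x_i),\qquad \ddot y+2\dot x=y\sum m_i\sigma_i .
\end{equation}

We recall Moser's regularization \cite{Moser,AFKP,CJK}. Near a collision with $q_i$, put $Q=q-q_i$ and
\begin{equation}\label{moser}
\xi=\Big(\frac{|p|^2-1}{|p|^2+1},\ \frac{-2p}{|p|^2+1}\Big),\qquad
\eta=\Big(-p\cdot Q,\ \frac{|p|^2+1}2\,Q-(p\cdot Q)\,p\Big).
\end{equation}
These are coordinates on $T^*\mathbb S^2$ or $T^*\mathbb S^3$, in which $\lambda=\eta\cdot d\xi-d\eta_0$ and $r_i=(1-\xi_0)|\eta|$. For $\eta\neq0$, the function $r_i(H-c)$ extends smoothly across the fiber $\xi_0=1$, where it equals $|\eta|-m_i$. Adding the sphere $\{\xi_0=1,\ |\eta|=m_i\}$ for $i=1,2$ gives the regularized level $\St$.

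The form $\lambda$ and the vector field
\[
X:=\frac{X_H}{1+V}
\]
extend smoothly to $\St$. The field $X$ has no zeros and is nowhere tangent to the two collision spheres, so collision times are isolated. The sets $\{|q|\leq R\}\subset\St$ are compact. Since $|v|=O(|q|)$ at infinity, $X$ is complete. From now on Definition~\ref{def} is applied to $(\St,\omega,X)$.

From \eqref{H} we obtain
\begin{equation}\label{lagr}
\lambda(X_H)=|p|^2-J=\tfrac12|p|^2+V+H .
\end{equation}
This gives the following fact, noted for $c>0$ in \cite{Nicholls}.

\begin{proposition}\label{high}
For $c\geq0$ the level $\St$ is of contact type.
\end{proposition}

\begin{proof}
By \eqref{lagr}, $\lambda(X)\geq V/(1+V)$. The right-hand side is positive and tends to $1$ at collisions.
\end{proof}

\section{A Liouville Vector Field with a Moving Center}

In this section we work on the open set $\M:=\{H<c_*\}$ of the unregularized phase space.

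\subsection{The angular momenta about the primaries}

For $a\in\mathbb R$ let
\[
J_a:=(x-a)^2+y^2+(x-a)\dot y-y\dot x .
\]
This is the vertical angular momentum, in the inertial frame, of the motion relative to the point $(a,0,0)$. In particular $J=J_{x_0}$. We have
\begin{equation}\label{Ja}
J_a=S-aP+a^2+\tfrac34,
\end{equation}
where
\[
P:=2x+\dot y,\qquad S:=x^2+y^2+x\dot y-y\dot x-\tfrac34 .
\]
We will use repeatedly that
\begin{equation}\label{axis}
xP-S=x^2+\tfrac34\qquad\text{when }y=0 .
\end{equation}
Put
\[
j_i:=J_{x_i}-1=S-x_iP,\qquad N:=m_1\sigma_1j_1+m_2\sigma_2j_2 .
\]
By \eqref{motion}, $\dot P=y\sum m_i\sigma_i$ and $\dot S=y\sum m_i\sigma_ix_i$. Therefore
\begin{equation}\label{rotation}
S\dot P-P\dot S=yN .
\end{equation}
The next estimate is the reason why the threshold is $H(L_4)$.

\begin{lemma}\label{key}
On $\M$ we have $N>c_*-H>0$. In particular $(P,S)\neq(0,0)$ on $\M$.
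\end{lemma}

\begin{proof}
Let $u=(|v|^2+z^2)^{1/2}$. We have
\[
j_i-(r_i^2-1)=(x-x_i,\,y,\,z)\cdot(\dot y,\,-\dot x,\,-z),
\]
so $|j_i-(r_i^2-1)|\leq r_iu$ by the Cauchy--Schwarz inequality. Since $\sigma_i$ has the sign of $r_i^2-1$,
\[
N\geq m_1\Phi(r_1)+m_2\Phi(r_2),\qquad \Phi(r):=|r-r^{-2}|\,\big(|r-r^{-1}|-u\big).
\]
Set
\[
\delta=|r-1|,\qquad A(r)=\frac{r^2+r+1}{2r^2},\qquad B(r)=\frac{r^2+r+1}{2r(r+2)} .
\]
Then $|r-r^{-2}|=2\delta A(r)$, $|r-r^{-1}|=\delta(r+1)/r$ and $w(r)=\delta^2(r+2)/r$. Expanding the squares gives the two identities
\begin{align*}
\Phi(r)&=A(r)\Big[w(r)-u^2+(u-\delta)^2\Big],\\
\Phi(r)&=B(r)\Big[w(r)-u^2+\Big(u-\delta\,\frac{r+2}r\Big)^2\Big].
\end{align*}
Hence
\begin{equation}\label{kappa}
\Phi(r)\geq\kappa\,\big(w(r)-u^2\big)
\end{equation}
for every $\kappa\in[B(r),A(r)]$. If $w(r)\geq u^2$, then \eqref{kappa} holds for every $\kappa\leq A(r)$.

The rest of the argument is symmetric in the two indices, so assume $r_1\leq r_2$. Take $\kappa=A(r_2)>\frac12$. Then \eqref{kappa} holds at $r_2$. As $A$ is decreasing, $\kappa\leq A(r_1)$. We check \eqref{kappa} at $r_1$ in three cases, using
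\[
2A(r)=1+\frac1r+\frac1{r^2},\qquad 2B(r)=1+\frac{1-r}{r(r+2)},\qquad |r_2-1|\leq r_1 .
\]
\begin{enumerate}
\item If $r_1\geq1$, then $2B(r_1)\leq1<2\kappa$.
\item If $\frac12\leq r_1<1$, then $r_2<2$, and $2B(r_1)\leq\frac75<\frac32<2\kappa$.
\item If $r_1<\frac12$, then $\frac12<r_2<\frac32$, so $w(r_2)<\frac54<w(r_1)$. By \eqref{energy}, $u^2<\sum m_iw(r_i)<w(r_1)$.
\end{enumerate}
Summing \eqref{kappa} with weights $m_i$ and using \eqref{energy}, we get $N\geq2\kappa(c_*-H)>c_*-H$.
\end{proof}

Consider now
\[
\Pi:=\{P=0,\ S>0\}\subset\M .
\]
By Lemma~\ref{key}, this hypersurface is closed in $\M$. By \eqref{axis}, $y\neq0$ on $\Pi$. By \eqref{rotation},
\begin{equation}\label{transverse}
\sgn(y)\,\dot P>0\qquad\text{on }\Pi .
\end{equation}
As a point of $\Sigma_c$ approaches a collision with $q_i$, we have $r_i|v|\to0$, and so
\begin{equation}\label{collision}
j_i\to-1,\qquad r_iP\to0 .
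\end{equation}
Since $j_i>0$ on $\Pi$, the set $\Pi\cap\Sigma_c$ is closed in $\St$ for $c<c_*$. We denote it again by $\Pi$.

\subsection{The primitive and its transversality}

For a fixed $a$, let $(\rho,\theta)$ be polar coordinates centered at $(a,0)$. In the canonical coordinates $(\rho,\theta,z;\,p_\rho=\dot\rho,\,J_a,\,p_z)$, the Liouville field $p_\rho\partial_{p_\rho}+\theta\partial_\theta+p_z\partial_{p_z}$ has primitive $\lambda-d\big(\theta J_a+(a-x_0)y\big)$. We use this expression with the variable center $a=S/P$, for which $J_a=a^2+\frac34$.

To be precise, put
\[
\zeta:=P\,(x+iy)-S,\qquad \Omega:=\{(x,y,P,S)\in\mathbb R^4:\ \zeta\notin(-\infty,0]\}.
\]
On $\Omega$ let $\theta:=\Arg\zeta\in(-\pi,\pi)$. Where $P\neq0$, define
\begin{equation}\label{F}
a:=\frac SP,\qquad F:=-\big(a^2+\tfrac34\big)\theta-(a-x_0)\,y .
\end{equation}

\begin{lemma}\label{regular}
$F$ extends to a smooth function on $\M\setminus\Pi$. For $c<c_*$, its restriction to $\Sigma_c\setminus\Pi$ extends continuously to $\St\setminus\Pi$, with value $0$ at collisions.
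\end{lemma}

\begin{proof}
Near a point of $\Omega$ with $P=0$ we have $S<0$. With $b=P/S$,
\[
\theta=\operatorname{Im}\log\big(1-b(x+iy)\big),\qquad F=x_0y-\tfrac34\theta-\frac{\theta+by}{b^2}.
\]
The power series of the logarithm shows that $F$ is smooth at $b=0$. So $F$ is smooth on $\Omega$, and it vanishes where $y=0$.

Every point of $\M\setminus\Pi$ gives a point of $\Omega$. Indeed, $\zeta$ is not real if $Py\neq0$. If $P=0$, then $\zeta=-S>0$ by Lemma~\ref{key}. If $y=0$, then $\zeta>0$ by \eqref{axis}.

Now let a point of $\Sigma_c$ approach a collision with $q_i$. By \eqref{collision},
\[
\zeta=P\,(x-x_i+iy)-j_i\to1 .
\]
If $|P|\geq1$, then $a=x_i+j_i/P$ is bounded and $\theta,y\to0$, so $F\to0$. If $|P|\leq1$, then $(x,y,P,S)$ approaches the compact subset $\{(x_i,0,P,x_iP-1):|P|\leq1\}$ of $\Omega$, on which $F=0$.
\end{proof}

Let $Y$ be the Liouville vector field on $\M\setminus\Pi$ defined by $i_Y\omega=\lambda+dF$. Then $dH(Y)=\lambda(X_H)+\dot F$.

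\begin{theorem}\label{liouville}
On $\M\setminus\Pi$ we have $dH(Y)\geq\dot z^2$, with strict inequality where $Py\neq0$. Moreover, for every regular value $c<c_*$ and every orbit segment $\Gamma\subset\St\setminus\Pi$,
\begin{equation}\label{positive}
\int_\Gamma\lambda+[F]_\Gamma>0 .
\end{equation}
\end{theorem}

\begin{proof}
We first compute $dH(Y)$, then determine its sign, and finally integrate. By continuity, we may assume $P\neq0$ in the first two parts.

\medskip
\noindent{\bf First part.} Let $\epsilon=\sgn P$ and $\rho=|\zeta/P|>0$. Define real numbers $v_\rho,v_\theta$ by the second of the equations
\[
x-a+iy=\epsilon\rho e^{i\theta},\qquad \dot x+i\dot y=\epsilon(v_\rho+iv_\theta)e^{i\theta}.
\]
By \eqref{Ja},
\[
J_a=\rho^2+\rho v_\theta=a^2+\tfrac34>0 .
\]
Differentiating the first equation, in which $a$ also varies, gives
\[
\dot\theta=\frac{v_\theta}\rho+\frac{\dot a\,y}{\rho^2}.
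\]
Consequently
\begin{align*}
\lambda(X_H)&=|v|^2+(x-x_0)\dot y-y\dot x
=v_\rho^2+\dot z^2+\frac{J_av_\theta}\rho+(a-x_0)\dot y,\\
\dot F&=-\frac{J_av_\theta}\rho-(a-x_0)\dot y-\dot a\Big(2a\theta+y+\frac{J_a\,y}{\rho^2}\Big).
\end{align*}
By \eqref{rotation}, $\dot a=-yN/P^2$. Since $y=\epsilon\rho\sin\theta$, we obtain
\begin{equation}\label{rate}
dH(Y)=v_\rho^2+\dot z^2+\frac{N\rho\sin\theta}{P^2}
\Big[2\epsilon a\,\theta+\Big(\rho+\frac{J_a}\rho\Big)\sin\theta\Big].
\end{equation}

\noindent{\bf Second part.} We claim that
\begin{equation}\label{cos}
2\epsilon a+\Big(\rho+\frac{J_a}\rho\Big)\cos\theta>0 .
\end{equation}
Keep $q$, $v_\theta$, $\dot z$ and the number $a$ fixed, and replace $v_\rho$ by $sv_\rho$, with $0\leq s\leq1$. This does not increase $|v|$, so it defines a path in $\M$. Along the path $J_a=\rho^2+\rho v_\theta$ is constant, so $S=aP$ by \eqref{Ja}. By Lemma~\ref{key}, $P$ cannot vanish on the path, and hence $\epsilon P>0$ also at $s=0$. There
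\[
\epsilon P=\epsilon(2x+\dot y)=2\epsilon a+(2\rho+v_\theta)\cos\theta ,
\]
which is the left-hand side of \eqref{cos}. This proves the claim.

If $y=0$, the last term of \eqref{rate} vanishes. If $y\neq0$, then $0<|\theta|<\pi$, and $\sin\theta/\theta>\cos\theta$. By \eqref{cos}, the bracket in \eqref{rate} has the sign of $\theta$. As $N>0$, the last term of \eqref{rate} is positive.

\medskip
\noindent{\bf Third part.} The segment $\Gamma$ contains finitely many collisions, and $F$ is continuous at them. So \eqref{positive} follows if $dH(Y)$ does not vanish identically on any collision-free time interval.

Suppose that it does. Then $\dot z\equiv0$ and $Py\equiv0$ on that interval. By \eqref{rotation}, $P$ cannot vanish identically on an interval where $y\neq0$. So $y\equiv0$, and \eqref{motion} gives $\dot x\equiv0$. The orbit is then an equilibrium, which is impossible on a regular level.
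\end{proof}

\section{Energies Below the Last Critical Value}

Fix a regular value $c<c_*$. It remains to deal with $\Pi$ and with infinity. The set $\U:=\{V<\frac18\}\subset\St$ has compact complement. On $\U$ we have $r_1,r_2>7$. By \eqref{H}, \eqref{Ja} and $c<-\frac{11}8$, we also have
\begin{equation}\label{far}
J=\tfrac12|p|^2-V-c>\tfrac54,\qquad S-x_0P=J-x_0^2-\tfrac34>\tfrac14\qquad\text{on }\U .
\end{equation}

\begin{lemma}\label{forms}
There are closed one-forms $\beta$ and $\gamma$ on $\St$ such that:
\begin{enumerate}
\item[\textup{(a)}] $\beta(X)\geq0$ everywhere, and $\beta(X)>0$ on $\Pi$;
\item[\textup{(b)}] $\gamma$ is exact on $\St\setminus\Pi$;
\item[\textup{(c)}] $\gamma(X_H)\geq1-O(1/|q|)$ as $|q|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\{|P|\leq\frac14,\ S\geq0\}\subset\Sigma_c$. On $K$ we have $j_i\geq-\frac18$, so $K$ is closed in $\St$ by \eqref{collision}. Also $y\neq0$ on $K$, because \eqref{axis} gives $S\leq\frac14P^2-\frac34$ when $y=0$.

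The open conditions
\[
S>0,\qquad \sum m_i\sigma_i>0
\]
hold on $K\cap\U$, by \eqref{far} and $r_i>7$. They hold on $K\cap\{P=0\}$, where $N=S\sum m_i\sigma_i$. Since $K\setminus\U$ is compact, they hold on $K_\varepsilon:=K\cap\{|P|\leq\varepsilon\}$ for some $\varepsilon\in(0,\frac14)$. In particular, the boundary of $K_\varepsilon$ lies in $\{|P|=\varepsilon\}$.

Choose a smooth $\psi\geq0$ with compact support in $(-\varepsilon,\varepsilon)$, with $\psi(0)>0$ and $\int\psi=1$. On $K_\varepsilon$ define
\[
\beta:=\sgn(y)\,\psi(P)\,dP,\qquad
f:=\sgn(y)\Big(\int_{-\infty}^P\psi-\mathbf 1_{\{P>0\}}\Big),
\]
and extend both by zero. Then $\beta$ is smooth and closed. On $\St\setminus\Pi$ the function $f$ is smooth and $df=\beta$. On $K_\varepsilon$ we have $\beta(X_H)=\psi(P)\,|y|\sum m_i\sigma_i$, which proves (a).

By \eqref{far}, $\varrho>0$ on $\U$ and $\Pi\cap\U=\{P=0\}\cap\U$. At a point of $\U$ with $y=0$, equations \eqref{axis} and \eqref{far} give $(x-x_0)P>0$. Hence
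\[
\widetilde\vartheta:=\Arg\big(P\,(x-x_0+iy)\big)
\]
is a smooth primitive of $d\vartheta$ on $\U\setminus\Pi$. On both sides of $\Pi\cap\U$, and close to it,
\[
\widetilde\vartheta+\pi f=\Arg(x-x_0+iy)+\pi\sgn(y)\Big(\int_{-\infty}^P\psi-1\Big).
\]
So $\widetilde\vartheta+\pi f$ extends smoothly to $\U$. Let $\chi$ be a smooth function with support in $\U$, equal to $1$ outside a compact set, and put
\[
\gamma:=\pi\beta+d\Big(\chi\cdot\big((q-q_0)\cdot p-\widetilde\vartheta-\pi f\big)\Big).
\]
This form is closed and satisfies (b).

Outside a compact set, $\gamma=d\big((q-q_0)\cdot p\big)-d\vartheta$. Since $\dot\vartheta=J/\varrho^2-1$, there we have
\[
\gamma(X_H)=|p|^2+(q-q_0)\cdot\nabla V+1-\frac J{\varrho^2}.
\]
From $1<J\leq\varrho|p|$ we get $J/\varrho^2\leq J^2/\varrho^2\leq|p|^2$. Finally, $(q-q_0)\cdot\nabla V=O(1/|q|)$. This proves (c).
\end{proof}

\begin{theorem}\label{low}
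For every regular value $c<H(L_4)$, the level $\St$ is of contact type. The contact form can be chosen with complete Reeb flow.
\end{theorem}

\begin{proof}
We apply Proposition~\ref{criterion} to $\alpha_0:=\lambda+(2-c)\gamma$. By \eqref{lagr} and Lemma~\ref{forms}(c), $\alpha_0(X_H)\geq2-O(1/|q|)$. Since $V\to0$ at infinity, (H1) holds. Hypothesis (H2) is Lemma~\ref{forms}(a). By Lemma~\ref{forms}(b), $\alpha_0=\lambda+dG_0$ on $\St\setminus\Pi$ for some smooth $G_0$. So (H3) holds with $G=F-G_0$, by Lemma~\ref{regular} and Theorem~\ref{liouville}.

We obtain a primitive $\alpha$ with $\inf\alpha(X)>0$. Its Reeb field is a bounded multiple of the complete field $X$, and is therefore complete.
\end{proof}

The construction also restricts the periodic orbits. Perdomo \cite{Perdomo} showed that periodic orbits in a small disk around $L_4$ move clockwise. Below $H(L_4)$ there is a global statement of this kind.

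\begin{corollary}
Let $\Gamma$ be a collision-free periodic orbit on a regular level $c<H(L_4)$. The winding numbers of its projection to the $xy$-plane around $L_4$ and around $L_5$ are both nonpositive. If both vanish, then $\int_\Gamma\lambda>0$.
\end{corollary}

\begin{proof}
The hypersurfaces $\Pi^\pm=\Pi\cap\{\pm y>0\}$ are closed in $\M$. Co-orient them by $\pm dP$. By \eqref{transverse}, all their intersections with $\Gamma$ are positive. The homotopy $(q,sv)$, $0\leq s\leq1$, moves $\Gamma$ within $\M$ into $\{v=0\}$. On that set $\Pi^\pm$ is given by $x=0$, $\pm y>\sqrt3/2$, with co-orientation $\pm dx$. So the number of crossings of $\Pi^\pm$ is the clockwise winding number around the triangular point $(0,\pm\sqrt3/2)$. If there are no crossings, \eqref{positive} applies.
\end{proof}

\section{Energies Between the Last Critical Value and Zero}

The two lemmas of this section concern the planar problem. We do not need periodic orbits of negative action. Orbit segments suffice, provided their endpoints stay in a compact set.

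\begin{lemma}\label{excursion}
Let $c<0$. For all large $R$, the set $\mathcal V:=\{\varrho\geq R,\ \dot\vartheta<0\}\subset\Sigma_c$ contains orbit segments whose endpoints lie in a fixed compact subset of $\mathcal V$ and whose actions $\int\lambda$ tend to $-\infty$.
\end{lemma}

\begin{proof}
Let $E=\{\varrho\geq R,\ |J+c|\leq|c|/8\}\subset\Sigma_c$. For $R$ large we have $V\leq|c|/8$ and $\dot\vartheta=J/\varrho^2-1<0$ on $E$. So $E\subset\mathcal V$. By \eqref{H}, $\frac12|p|^2\leq|c|/4$ on $E$. Together with \eqref{lagr}, this gives
\[
|\dot\varrho|\leq|p|\leq\sqrt{|c|},\qquad \lambda(X_H)\leq c/2 .
\]
For $R$ large we also have on $E$, with $C$ independent of $R$,
\begin{gather*}
\ddot\varrho=\frac{J^2}{\varrho^3}+\partial_\varrho V\leq-\frac1{2\varrho^2},\\
|\dot J|=m_1m_2\,|y|\,|r_1^{-3}-r_2^{-3}|\leq\frac C{\varrho^3}\leq\frac{2C}R\,|\ddot\varrho| .
\end{gather*}
Take $R$ so large that in addition $2C\sqrt{|c|}/R<|c|/16$.

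For large $D$, start an orbit at
\[
q=(x_0+D,0),\qquad v=\big(0,-\sqrt{D^2+2V+2c}\,\big).
\]
Initially $\dot\varrho=0$ and $J=D^2-D\sqrt{D^2+2V+2c}$. This tends to $-c$ as $D\to\infty$, so we may assume $|J+c|<|c|/16$ at the initial point.

Follow the orbit in either time direction while it stays in $E$. Since $\ddot\varrho$ has constant sign, $J$ changes by at most $(2C/R)|\dot\varrho|<|c|/16$. So the orbit can leave $E$ only through $\varrho=R$. It does so in both directions, because $\varrho$ is strictly concave with its maximum at time $0$.

The resulting segment has its endpoints in the compact set $E\cap\{\varrho=R\}$. It lasts at least $2(D-R)/\sqrt{|c|}$, so its action is at most $-\sqrt{|c|}\,(D-R)$.
\end{proof}

The homology of $\St$ for $c>c_*$ was computed in \cite{Nicholls}. We need the following consequence, and include a direct proof.

\begin{lemma}\label{torsion}
If $c>c_*$, every closed one-form on $\St$ is exact on $\mathcal V$.
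\end{lemma}

\begin{proof}
By \eqref{energy}, every position is allowed and $v$ never vanishes. So $(q,v/|v|)$ identifies $\Sigma_c$ with $(\mathbb C\setminus\{q_1,q_2\})\times\mathbb S^1$. A class in $H_1(\Sigma_c)\cong\mathbb Z^3$ is given by the winding numbers of $q-q_1$, $q-q_2$ and $v$. The set $\mathcal V$ retracts onto a large circle equipped with its clockwise tangent velocities. Hence $H_1(\mathcal V)$ is generated by a loop of class $(1,1,1)$.

For $k=1,2$ and small $\delta>0$ consider the loops
\[
q=q_k+\delta e^{2is},\qquad v=|v|e^{is},\qquad 0\leq s\leq2\pi .
\]
Their classes are $(2,0,1)$ and $(0,2,1)$. In complex notation, \eqref{moser} reads $\eta=\big(-p\cdot Q,\ \frac12(Q-p^2\overline Q)\big)$. As $\delta\to0$ we have $p=v+O(1)$ and $\delta|v|^2\to2m_k$. So the loop converges uniformly to the single point $\xi=(1,0,0)$, $\eta=(0,-m_k,0)$ of $\St$. Both loops are therefore contractible in $\St$.

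Their sum has class $2\cdot(1,1,1)$. It follows that a closed one-form on $\St$ has no periods on $\mathcal V$.
\end{proof}

\begin{theorem}\label{gap}
If $H(L_4)<c<0$, then $\St$ is not of contact type, in either the planar or the spatial problem.
\end{theorem}

\begin{proof}
Suppose that $d\alpha=\omega$ and $\alpha(X)>0$. The planar level is an invariant submanifold of the spatial one, and both conditions pass to it. So it suffices to treat the planar problem. By Lemma~\ref{torsion}, $\alpha=\lambda+dG$ on $\mathcal V$ for some smooth $G$. For the segments $\Gamma$ of Lemma~\ref{excursion},
\[
0<\int_\Gamma\alpha=\int_\Gamma\lambda+[G]_\Gamma .
\]
The last term is bounded, while $\int_\Gamma\lambda\to-\infty$. This is a contradiction.
\end{proof}

\begin{remark}
Lemma~\ref{excursion} holds for every $c<0$. So at negative energy no form $\lambda+dG$ satisfies Definition~\ref{def} on the whole of $\St$, and the non-exact correction in Section 5 cannot be avoided. Below $H(L_4)$ the forbidden regions supply the cohomology needed for it.
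\end{remark}

Combining Proposition~\ref{high} with Theorems~\ref{low} and~\ref{gap}, we obtain our main result.

\begin{theorem}\label{main}
Consider the planar or spatial circular restricted three-body problem with masses $m_1,m_2>0$, $m_1+m_2=1$, and let $c$ be a regular value of $H$. The regularized energy hypersurface $\St$ is of contact type if and only if
\[
c<H(L_4)=-\tfrac12(3-m_1m_2)\qquad\text{or}\qquad c\geq0 .
\]
\end{theorem}

\section{Conclusions and Open Problems}

For every mass ratio, the regularized flow is a positively reparametrized Reeb flow at all regular energies outside the interval $(H(L_4),0)$, and at none inside it. This answers the question of \cite{Nicholls} and gives the exact range in which the expectation of \cite{AFKP} holds in this sense.

The sign in Definition~\ref{def} is used in Theorem~\ref{gap}. The forms constructed in \cite{AFKP} have this sign, although the definition given there does not prescribe one. We have not decided whether the levels with $H(L_4)<c<0$ admit a primitive with $\alpha(X)<0$ everywhere, that is, a transverse Liouville field pointing towards lower energy.

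It would also be interesting to identify the contact structures on the non-compact levels with $H(L_2)<c<H(L_4)$, and in particular to decide whether they are tight. A related question is whether the finite energy foliations of \cite{LS1,LS2} extend to this range.

\end{document}
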